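\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times,enumitem,framed,hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\viol}{\mathsf{viol}}
\newcommand{\Probe}{\texttt{probe}}
\newcommand{\Descend}{\texttt{descend}}
\newcommand{\Explore}{\texttt{explore}}
\newcommand{\Trial}{\texttt{trial}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\begin{document}

\title{Adaptive Monotonicity Testing on Hypergrids:\\ An $O(\sqrt d/\eps)$ Tester for Boolean Functions in $d$ Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an adaptive, one-sided monotonicity tester for Boolean functions $f\colon[n]^d\to\{0,1\}$ that makes $O(\sqrt d/\eps)$ queries. The bound holds for all $n$, $d$ and $\eps$, with an absolute constant and no logarithmic factors. It extends to measurable functions on $\RR^d$ under product measures. Black, Chakrabarty and Seshadhri obtained $\widetilde O(d^{5/6}\eps^{-4/3})$ (SODA 2020) and later $d^{1/2+o(1)}\eps^{-2}$ (FOCS 2023). Our bound also improves the $\widetilde O(\sqrt d/\eps^2)$ bound of Khot, Minzer and Safra for the hypercube. For even $n$ and $2^{-\sqrt d}\le\eps\le\eps_c$ it is optimal up to a factor $O(d^c)$, for any fixed $c>0$. No non-adaptive one-sided tester can attain it.

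The proof starts from a directed isoperimetric inequality in which a violation along a line is weighted by the reciprocal of its length. The tester finds such a violation by a local search whose cost is inversely proportional to the amount of noise that its endpoints tolerate. A branching process supplies starting points for all noise rates at once, at constant expected cost.
\end{abstract}

\section{Introduction}

Order the hypergrid $[n]^d$ coordinate-wise by $\prec$. A \emph{violation} of $f\colon[n]^d\to\{0,1\}$ is a pair $x\prec y$ with $f(x)=1$ and $f(y)=0$, and $f$ is monotone if it has none. Let $\eps_f$ be the least fraction of values that must be changed to make $f$ monotone. A monotonicity tester receives $\eps\in(0,1)$ and query access to $f$. With probability at least $2/3$, it must accept if $f$ is monotone and reject if $\eps_f\ge\eps$. It is \emph{one-sided} if it never rejects a monotone function, and \emph{non-adaptive} if its queries do not depend on earlier answers.

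On the hypercube ($n=2$), the edge tester of Goldreich et al.~\cite{GGLRS} makes $O(d/\eps)$ queries. Khot, Minzer and Safra~\cite{KMS}, henceforth KMS, brought the dependence on $d$ down to $\widetilde O(\sqrt d/\eps^2)$, at the price of a second factor $1/\eps$. On general hypergrids, Berman, Raskhodnikova and Yaroslavtsev~\cite{BRY} give a tester with $O((d/\eps)\log(d/\eps))$ queries, and an adaptive one with $O(1/\eps)$ queries when $d$ is constant. The first bound that is both sublinear in $d$ and independent of $n$ is the $\widetilde O(d^{5/6}\eps^{-4/3})$ of Black, Chakrabarty and Seshadhri~\cite{BCS20}, which is our point of departure. The same authors later reached $d^{1/2+O(1/\log\log d)}\eps^{-2}$~\cite{BCS23b}. These bounds are incomparable, since each gain in $d$ has been paid for in $\eps$. \emph{Can a single tester have square-root dependence on $d$, linear dependence on $1/\eps$, and no dependence on $n$?} We show that it can, with no further loss.

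\begin{theorem}\label{thm:main}
There is an adaptive randomized algorithm that, for all $n,d\ge1$, $\eps\in(0,1)$ and $f\colon[n]^d\to\{0,1\}$, makes $O(\sqrt d/\eps)$ queries to $f$ and (a) always accepts if $f$ is monotone, and (b) rejects with probability $>2/3$ if $\eps_f\ge\eps$. The implied constant is absolute.
\end{theorem}

\noindent\textbf{Continuous Domains.} We use the model of~\cite{BCS20}. Distance is measured under a product measure $\prod_i\mu_i$ on $\RR^d$, where each $\mu_i$ has a density and can be sampled by the tester.

\begin{theorem}\label{thm:cont}
For every such product measure, monotonicity of measurable functions $f\colon\RR^d\to\{0,1\}$ has an adaptive, one-sided tester with $O(\sqrt d/\eps)$ queries.
\end{theorem}

\noindent\textbf{Optimality.} The testers of~\cite{BCS20,BCS23b} are non-adaptive, and ours is not. Part (b) below shows that a one-sided tester cannot avoid this. Part (a) is a consequence of the recent lower bound of Chen, Chen, Cui, Pires and Stockwell~\cite{CCCPS} for constant $\eps$.

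\begin{theorem}\label{thm:lower}
Let $n$ be even.
\begin{enumerate}[label=(\alph*),noitemsep]
\item For each $c>0$ there is $\eps_c>0$ such that, for large $d$ and $2^{-\sqrt d}\le\eps\le\eps_c$, every monotonicity tester on $[n]^d$ makes $\Omega_c(d^{1/2-c}/\eps)$ queries.
\item There is $\eps_1>0$ such that, for $d^{-1/2}\le\eps\le\eps_1$, every non-adaptive one-sided tester on $[n]^d$ makes $\Omega(\sqrt d/\eps^2)$ queries.
\end{enumerate}
\end{theorem}

\subsection{Isoperimetry with Harmonic Weights}

An \emph{axis violation} is a violation $e=(x,y)$ whose endpoints differ in a single coordinate $i$. Its length is $|e|=y_i-x_i$. A tester that starts at $x$ and does not know $y_i$ has little chance of guessing it when $e$ is long. It is therefore natural to give $e$ the weight $1/|e|$. Write $\mu$ for the uniform measure on $[n]^d$, and for $V\subseteq[n]^d$ put
\[
H_f(V):=n^{-d}\sum_{e}\frac1{|e|},
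\]
where $e$ ranges over the axis violations with no endpoint in $V$.

\begin{theorem}[Harmonic Isoperimetry]\label{thm:iso}
For every $f\colon[n]^d\to\{0,1\}$ and every $V\subseteq[n]^d$,
\[
\eps_f\le 11\left(\sqrt d\,\mu(V)+H_f(V)\right).
\]
\end{theorem}

For $n=2$ this follows, up to the constant, from the directed Talagrand inequality of KMS as sharpened by Pallavoor, Raskhodnikova and Waingarten~\cite{PRW}. The hypergrid Talagrand inequality of~\cite{BCS23a} loses a factor $\log n$ and does not discount long violations. The discount is what allows our tester to avoid a loss that grows with $n$.

\subsection{Related Work}

The first sublinear testers for the hypercube are due to Chakrabarty and Seshadhri~\cite{CS16} and Chen, Servedio and Tan~\cite{CST}. Fischer et al.~\cite{FLNRRS} proved an $\Omega(\sqrt d)$ bound for non-adaptive one-sided testers. Lower bounds for adaptive testers rose from $\widetilde\Omega(d^{1/4})$~\cite{BB} through $\widetilde\Omega(d^{1/3})$~\cite{CWX} to $\Omega(d^{1/2-c})$~\cite{CCCPS}.

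For hypergrids, Dodis et al.~\cite{DGLRRS} gave an $\widetilde O(d/\eps)$ tester, and~\cite{BCS18} gave one that is sublinear in $d$ and polylogarithmic in $n$. The domain reduction theorem of~\cite{BCS20} removed the dependence on $n$, and Harms and Yoshida~\cite{HY} found a simpler reduction. Testers with $\widetilde O(n^3\sqrt d/\eps^2)$ and $\widetilde O(n\sqrt d/\eps^2)$ queries appear in~\cite{BKKM} and~\cite{BCS23a}.

The closest adaptive algorithm is that of Chakrabarty and Seshadhri~\cite{CS19}, which tests hypercube functions of total influence $I$ with $I\cdot\mathrm{poly}(\eps^{-1}\log d)$ queries. From it we take the idea of combining undirected noise with a binary search for a violation whose endpoints are both stable. Moves within random intervals of all dyadic lengths come from~\cite{BCS23b}. Our proof of Theorem~\ref{thm:iso} uses the doubling argument over random sets of directions from~\cite{KMS,PRW} and the tracker functions of~\cite{BCS23a}, with isotonic regression in place of sorting. The reading of directed isoperimetry as a flow with vertex capacities is developed in~\cite{CS24}.

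\subsection{Further Remarks}

\noindent\textbf{Other Notions of Distance:} The same algorithm tests monotonicity of $f\colon[n]^d\to[0,1]$ in the normalized $L_p$ distance of~\cite{BRY} with $O(\sqrt d/\eps^p)$ queries, for every $p\ge1$. See \S\ref{sec:tester}.

\smallskip
\noindent\textbf{What Remains Open:} We do not prove a lower bound that matches Theorem~\ref{thm:main} up to a constant factor. The gap of $d^c$ is inherited from~\cite{CCCPS}. Our adaptive lower bound also does not cover $\eps<2^{-\sqrt d}$.

\section{Proving Theorem~\ref{thm:main}: Overview}\label{sec:overview}

Assume $n\ge2$. Norms, inner products and expectations over $[n]^d$ refer to $\mu$. All implied constants, and all constants named $c$, are positive and absolute, except in \S\ref{sec:lower}. We use Theorem~\ref{thm:iso} in the following dual form.

\begin{lemma}[Weights]\label{lem:weights}
The axis violations of $f$ can be given weights $0\le w(e)\le1/|e|$ such that $\sum_{e\ni x}w(e)\le\sqrt d$ for every $x$, and $\sum_e w(e)\ge\eps_f n^d/11$.
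\end{lemma}

The plan is to sample $O(\sqrt d/\eps)$ points and, at each of them, inspect about a $1/\sqrt d$ fraction of the possible moves. By Lemma~\ref{lem:weights}, this should meet a violation. The difficulty is to spend only $O(1)$ queries per point on average. We do so by making many moves at once, both upward and downward.

\paragraph{Cells and noise.} Let $h=\lceil\log_2n\rceil$ and $N=2^h$. Choose independent uniform \emph{shifts} $\theta_1,\dots,\theta_d\in\{0,\dots,N-1\}$. In coordinate $i$, the \emph{cells} are defined as follows.
\begin{itemize}[noitemsep]
\item The only cell of depth $0$ is $[n]$.
\item For $1\le j\le h$, the cells of depth $j$ are the nonempty sets $[n]\cap[\theta_i+qN2^{-j},\,\theta_i+(q+1)N2^{-j})$ with $q\in\mathbb Z$.
\item At every depth $j\ge h$, the cells are the singletons.
\end{itemize}
These are nested partitions into intervals. To draw $y\sim P_t(x)$, do the following independently in each coordinate $i$: draw an integer $G\ge0$ with $\Pr[G\ge j]=e^{-tj}$, and let $y_i$ be uniform in the depth-$G$ cell of $x_i$.

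Let $A_{i,j}$ be the operator that averages over depth-$j$ cells in coordinate $i$. These are commuting orthogonal projections, and $A_{i,j}A_{i,j'}=A_{i,\min(j,j')}$. Hence, as an operator on functions,
\[
P_t=\prod_{i=1}^d\prod_{j=0}^{h-1}\left(e^{-t}I+(1-e^{-t})A_{i,j}\right)=e^{-tL},\qquad L:=\sum_{i=1}^d\sum_{j=0}^{h-1}(I-A_{i,j}).
\]
So $P_t$ is a symmetric Markov semigroup. Define
\[
p_t(x):=\Pr_{y\sim P_t(x)}[f(y)\ne f(x)]=|f(x)-P_tf(x)|.
\]
Fix $\eta=1/200$, and call $x$ \emph{$t$-stable} if $p_t(x)\le\eta$. The next lemma says that $f$ has small noise sensitivity, unless a two-query test finds violations often. It is a hypergrid analogue of the influence bound in KMS.

\begin{lemma}[Noise Bound]\label{lem:noise}
Let $\viol_t:=\Pr[f(x\wedge y)=1,\ f(x)=0]$, where the shifts are random, $x$ is uniform, $y\sim P_t(x)$, and $\wedge$ is the coordinate-wise minimum. Then $\E_\theta\E_x\,p_t(x)\le20\,t\sqrt d+4\,\viol_t$.
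\end{lemma}

\paragraph{Local search.} Call an axis violation $e=(x,y)$ in direction $i$ \emph{well placed} if $x_i$ and $y_i$ lie in a common cell with at most $4|e|$ elements. Every $e$ is well placed with probability at least $1/2$ over the shifts. This is clear if $N\le4|e|$. Otherwise there is $j\ge1$ with $2|e|<N2^{-j}\le4|e|$, and the cells of depth $j$ separate $x_i$ from $y_i$ with probability $|e|/(N2^{-j})<1/2$.

If both endpoints of $e$ are $t$-stable, the move from one to the other changes the value of $f$ even in the presence of noise of rate $t$. It can then be found by group testing. A direct binary search would cost $\log d$ queries. We avoid this cost by abandoning harmless branches early.

\begin{lemma}[Local Probe]\label{lem:probe}
Fix $f$ and the shifts. There is a procedure $\Probe(x,t)$ with the following properties, where $s$ is the probability that it reports a violation.
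\begin{enumerate}[label=(\alph*),noitemsep]
\item For all $x$ and $t>0$, it makes $O(1+s\log^4(2d))$ queries in expectation.
\item If $\mathcal E$ is a set of well-placed axis violations containing $x$, and all their endpoints are $t$-stable, then $s\ge c\,t\sum_{e\in\mathcal E}1/|e|$.
\end{enumerate}
\end{lemma}

The logarithmic term in (a) is harmless because the tester stops at its first success.

\paragraph{Choosing the rate.} Put $t_k:=4^{-k}/\sqrt d$. To inspect a $1/\sqrt d$ fraction of the moves at rate $t_k$, we need $4^k$ probes. We pay this only at points that are unstable at rate $t_{k-1}$. Summing the probabilities of instability over $k$ would lose a logarithm. Instead we select a point with intensity proportional to $p_{t_{k-1}}(x)^2$, and these squares can be summed without loss. A branching process generates the required points for all $k$ together.

\begin{lemma}[One Trial]\label{lem:trial}
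Fix $f$, the shifts, and an integer $K\ge0$. Put $\tau=t_K$ and $\Gamma=\E p_\tau/(\tau\sqrt d)$. There is a procedure $\Trial$, given only $K$, the shifts and query access to $f$, with the following properties.
\begin{enumerate}[label=(\alph*),noitemsep]
\item In expectation, it starts $O(1+\Gamma)$ probes and makes $O(1+\Gamma)$ queries outside them.
\item With $w$ as in Lemma~\ref{lem:weights}, one of its probes reports a violation with probability at least
\[
\frac{c}{\sqrt d}\Big(n^{-d}\sum_{e\text{ well placed}}w(e)-\frac{\sqrt d}{\eta}\,\E p_\tau\Big).
\]
\end{enumerate}
\end{lemma}

The four lemmas are proved in \S\ref{sec:iso}--\S\ref{sec:trial} and combined in \S\ref{sec:tester}.

\section{Harmonic Isoperimetry: Proofs of Theorem~\ref{thm:iso} and Lemma~\ref{lem:weights}}\label{sec:iso}

For $u\colon[n]\to\RR$, let $\Pi u$ be its \emph{isotonic regression}, the non-decreasing function closest to $u$ in $\ell_2$. It is classical~\cite[Chapter 1]{RWD} that $\Pi u$ has the same sum as $u$, and that
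\begin{equation}\label{eq:maxmin}
\Pi u(b)=\max_{a\le b}\ \min_{a'\ge b}\ \frac{u(a)+\dots+u(a')}{a'-a+1}.
\end{equation}
In particular, $u\le v$ implies $\Pi u\le\Pi v$. Define
\[
\kappa(u,v):=\sum_{a<b}\frac{(u(a)-v(b))_+}{b-a}.
\]
Harmonic weights enter through the following property of $\Pi$.

\begin{claim}\label{clm:hop}
If $u\le v$, then $\sum_b(\Pi u(b)-v(b))_+\le\kappa(u,v)$ and $\sum_b(u(b)-\Pi v(b))_+\le\kappa(u,v)$.
\end{claim}
\begin{proof}
Taking $a'=b$ in \eqref{eq:maxmin} shows that $\Pi u(b)$ is at most the average of $u$ over some interval $[a_0,b]$. Since $u(b)\le v(b)$,
\[
\Pi u(b)-v(b)\le\sum_{a_0\le a<b}\frac{(u(a)-v(b))_+}{b-a_0+1}\le\sum_{a<b}\frac{(u(a)-v(b))_+}{b-a}.
\]
Summing over $b$ gives the first bound. Taking $a=b$ in \eqref{eq:maxmin} shows that $\Pi v(b)$ is at least the average of $v$ over some interval $[b,a']$. The second bound follows in the same way.
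\end{proof}

For $u,v\colon[n]^d\to\RR$, let $\Pi_iu$ be obtained by applying $\Pi$ on every line in direction $i$. Let $\kappa_i(u,v)$ be $n^{-d}$ times the sum of $\kappa(u,v)$ over those lines. Let $T$ be any composition of operators $\Pi_j$. We record three facts.
\begin{enumerate}[label=(P\arabic*)]
\item $T$ preserves order and mean. Therefore
\[
\|(Tu-Tv)_+\|_1\le\|T\max(u,v)-Tv\|_1=\|(u-v)_+\|_1,
\]
and so also $\|Tu-Tv\|_1\le\|u-v\|_1$.
\item For $j\ne i$, $\Pi_j$ preserves monotonicity in direction $i$, because $\Pi$ preserves order. So $Tu$ is monotone in every direction used by $T$, and $TTu=Tu$.
\item If $T$ does not use direction $i$, then $\kappa_i(Tu,Tv)\le\kappa_i(u,v)$. Indeed, $T$ acts in the same way on all slices $\{x_i=a\}$. Apply (P1), in dimension $d-1$, to slice $a$ of $u$ and slice $b$ of $v$ for each $a<b$.
\end{enumerate}

We also need an undirected inequality, which we prove by a standard semigroup argument. Write $z^{\oplus i}$ for $z$ with its $i$th sign flipped.

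\begin{claim}\label{clm:cube}
Let $g^0\le g\le g^1$ be real functions on $\{-1,1\}^r$. For uniform $z$,
\[
\E|g(z)-g(-z)|\le\pi\Big(\sqrt r\,\E[g^1-g^0]+\sum_{i=1}^r\E\big(g^0(z)-g^1(z^{\oplus i})\big)_+\Big).
\]
\end{claim}
\begin{proof}
Put $\Delta=g^1-g^0$ and $b_i(z)=(g^0(z)-g^1(z^{\oplus i}))_+$. Then $g(z)-g(z^{\oplus i})\le\Delta(z)+\Delta(z^{\oplus i})+b_i(z)$. Let $D_i$ be the discrete derivative and $T_\rho$ the noise operator of the cube~\cite{OD}. We get
\[
|D_ig(z)|\le\tfrac12\big((\Delta+b_i)(z)+(\Delta+b_i)(z^{\oplus i})\big).
\]
With $\psi=\mathrm{sign}(g-\E g)$, the Fourier expansion gives
\[
\E|g-\E g|=\sum_{S\ne\emptyset}\hat g(S)\hat\psi(S)=\int_0^1\sum_i\E[D_ig\cdot T_\rho D_i\psi]\,d\rho.
\]
Fix $z$, and let $z'$ have independent coordinates with means $\rho z_i$. The variables $(z'_i-\rho z_i)/\sqrt{1-\rho^2}$ are orthonormal, and their inner products with $\psi(z')$ are $\sqrt{1-\rho^2}\,T_\rho D_i\psi(z)$. By Bessel's inequality, $\sum_i(T_\rho D_i\psi(z))^2\le1/(1-\rho^2)$. Since $T_\rho D_i\psi$ does not depend on $z_i$, the integrand is at most
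\[
\sum_i\E\big[(\Delta+b_i)\,|T_\rho D_i\psi|\big]\le\frac{\sqrt r\,\E\Delta+\sum_i\E b_i}{\sqrt{1-\rho^2}}.
\]
Now use $\int_0^1(1-\rho^2)^{-1/2}d\rho=\pi/2$ and $\E|g(z)-g(-z)|\le2\,\E|g-\E g|$.
\end{proof}

Let $f^0$ and $f^1$ agree with $f$ outside $V$, and equal $0$ and $1$ respectively on $V$. Then $f^0\le f\le f^1$ and $\E[f^1-f^0]=\mu(V)$. The numbers $H_i:=\kappa_i(f^0,f^1)$ sum to $H_f(V)$.

\begin{claim}\label{clm:split}
Fix $R\subseteq[d]$ and a total order on $R$. For $A\subseteq R$, let $\Pi_A$ apply the operators $\Pi_i$, $i\in A$, in this order. For a uniformly random $A\subseteq R$,
\[
\E_A\|\Pi_Af-\Pi_{R\setminus A}f\|_1\le\pi\Big(\sqrt{|R|}\,\mu(V)+\sum_{i\in R}H_i\Big).
\]
\end{claim}
\begin{proof}
For each $x$, apply Claim~\ref{clm:cube} to the functions $A\mapsto\Pi_Af^0(x)$, $\Pi_Af(x)$, $\Pi_Af^1(x)$ on the cube of subsets of $R$, and average over $x$. By (P1), these functions are ordered as required and the first term averages to $\sqrt{|R|}\,\mu(V)$.

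For the second term, let $i\in R\setminus A$. Write $\Pi_A=T'T$ and $\Pi_{A\cup\{i\}}=T'\Pi_iT$, and put $u=Tf^0$ and $v=Tf^1$. By (P1), Claim~\ref{clm:hop} and (P3),
\[
\|(\Pi_{A\cup\{i\}}f^0-\Pi_Af^1)_+\|_1\le\|(\Pi_iu-v)_+\|_1\le\kappa_i(u,v)\le H_i.
\]
Likewise, $\|(\Pi_Af^0-\Pi_{A\cup\{i\}}f^1)_+\|_1\le\|(u-\Pi_iv)_+\|_1\le H_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Give each direction $i$ an independent uniform time $\zeta_i\in(0,1]$. Let $F_p$ be the result of applying to $f$ the operators $\Pi_i$ with $\zeta_i\le p$, in order of time. Put $a(p)=\E\|f-F_p\|_1$. Then $a(p)\le pd$, so $a(p)\to0$ as $p\to0$.

Let $A=\{i:\zeta_i\le p/2\}$ and $B=\{i:p/2<\zeta_i\le p\}$, each ordered by time. Then $F_{p/2}=\Pi_Af$ and $F_p=\Pi_B\Pi_Af$. By (P2) and (P1),
\[
\|F_p-\Pi_Bf\|_1=\|\Pi_B\Pi_Af-\Pi_B\Pi_Bf\|_1\le\|\Pi_Af-\Pi_Bf\|_1.
\]
Since $\Pi_Bf$ has the same distribution as $F_{p/2}$, this gives $a(p)\le a(p/2)+\E\|\Pi_Af-\Pi_Bf\|_1$.

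Condition on $R=A\cup B$ and on the residues $\zeta_i\bmod p/2$ for $i\in R$. Almost surely, the residues define an order on $R$ that extends the orders on $A$ and on $B$. Under this conditioning, $A$ is a uniform subset of $R$. Claim~\ref{clm:split} and Jensen's inequality yield
\[
a(p)\le a(p/2)+\pi\big(\sqrt{pd}\,\mu(V)+p\,H_f(V)\big).
\]
Summing over $p=1,\frac12,\frac14,\dots$ gives $a(1)\le\pi\big((2+\sqrt2)\sqrt d\,\mu(V)+2H_f(V)\big)$, and $\pi(2+\sqrt2)<11$.

Finally, $F_1$ is monotone with values in $[0,1]$. For uniform $\lambda\in[0,1]$, the monotone Boolean function $\one[F_1>\lambda]$ has expected distance $\|f-F_1\|_1$ from $f$. Hence $\eps_f\le a(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
Join a source to every point of $f^{-1}(1)$, and every point of $f^{-1}(0)$ to a sink, by arcs of capacity $\sqrt d$. Give each axis violation $e$ an arc of capacity $1/|e|$. Consider a cut, and let $V$ be the set of points whose source or sink arc it contains. The cut must contain every axis violation that avoids $V$. By Theorem~\ref{thm:iso}, its capacity is at least $\eps_fn^d/11$. Take $w$ to be a maximum flow.
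\end{proof}

\section{Noise Bound: Proof of Lemma~\ref{lem:noise}}

All probabilities in this section include the choice of shifts. Let $z=x\wedge y$. If $f(x)=1$ and $f(y)=0$, then either $f(z)=1$ and $f(y)=0$, or $f(x)=1$ and $f(z)=0$. The pair $(x,y)$ is exchangeable, so the first event has probability $\viol_t$. The second has probability $\E f(x)-\E f(z)+\viol_t$. Therefore
\[
\Pr[f(x)\ne f(y)]\le2\big(\E f(x)-\E f(z)\big)+4\,\viol_t.
\]
It remains to show that $\E f(x)-\E f(z)\le10\,t\sqrt d$. We may assume $t\sqrt d\le1/10$.

The coordinates of $z$ are independent. By exchangeability, $\Pr[z_i=a]=(1+\delta(a))/n$, where
\[
\delta(a)=\Pr[y_i>a\mid x_i=a]-\Pr[y_i<a\mid x_i=a].
\]
Let $m(a)=\min(a,n+1-a)$, and note that $m(a)<N$. Suppose $1\le j\le h$ and $m(a)\ge N2^{-j}$. Then the depth-$j$ cell of $a$ is a full interval of length $N2^{-j}$, and the position of $a$ within it is uniform. So the event $G=j$ contributes nothing to $\delta(a)$. Neither does the event $G>h$. Since $\Pr[G=j]\le t$,
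\[
|\delta(a)|\le t\sum_{j\ge0}\one[m(a)<N2^{-j}].
\]
The $j$th indicator equals $1$ on at most a $4\cdot2^{-j}$ fraction of $[n]$. Hence $\|\delta\|_2\le2t\sum_j2^{-j/2}\le7t$.

The density $\varphi$ of $z$ with respect to $\mu$ therefore satisfies $\|\varphi-1\|_2^2\le(1+49t^2)^d-1\le100\,t^2d$. By Cauchy--Schwarz, $|\E f(x)-\E f(z)|\le10\,t\sqrt d$. \qed

\section{Local Probe: Proof of Lemma~\ref{lem:probe}}

\subsection{Searching under a product distribution}

Let $\nu=\prod_i\nu_i$ be a known product distribution on $[n]^d$ with full support. Let $U_i\subseteq[n]$ be known final segments, possibly empty, with $\nu_i(U_i)\le1/100$. For $b\in U_i$ and $\alpha>0$, define
\[
a_i(b):=\E_{z\sim\nu}f(z)-\E_{z\sim\nu}[f(z)\mid z_i=b],\qquad
M(\alpha):=\sum_i\nu_i\big(\{b\in U_i:a_i(b)\ge\alpha\}\big).
\]
Thus $M(\alpha)$ is the total probability of the upward moves that lower the mean of $f$ by at least $\alpha$.

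\begin{lemma}\label{lem:search}
There is a procedure that reports a violation with probability $s\ge c\,M(1/2)$ and makes $O(1+s\log^4(2d))$ queries in expectation.
\end{lemma}

For a point $z$, put $\xi_i(z)=z_i$ if $z_i\in U_i$, and $\xi_i(z)=*$ otherwise. Let $\Lambda=20+\lceil\log_2d\rceil$. We use the following routine with $\alpha=1/2$ and with $\alpha=1/32$.

\begin{framed}
\noindent$\Descend(\alpha)$:
\begin{enumerate}[noitemsep]
\item Draw $y\sim\nu$ and put $\xi=\xi(y)$. Give each coordinate an independent uniform label in $\{0,1\}^\Lambda$. For a binary string $\sigma$, let $B_\sigma$ be the set of coordinates whose labels begin with $\sigma$, and let
\[
Q_\sigma:=\E_{z\sim\nu}f(z)-\E_{z\sim\nu}\big[f(z)\mid\xi_i(z)=\xi_i\text{ for all }i\in B_\sigma\big].
\]
\item Visit every string of length $20$. On visiting a string $\sigma$ of length $\ell$, use $O(\ell)$ fresh samples to estimate $Q_\sigma$ within $\alpha/4$, with failure probability at most $4^{-\ell}$. Say that $\sigma$ \emph{passes} if the estimate is at least $\alpha/2$. If $\sigma$ passes and $\ell<\Lambda$, visit $\sigma0$ and $\sigma1$.
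\item For each passing $\sigma$ of length $\Lambda$ such that $B_\sigma=\{i\}$ and $\xi_i\ne*$, draw $z\sim\nu$. Let $z'$ be $z$ with $z_i$ replaced by $\xi_i$. Query both points, and report $(z,z')$ if it is a violation.
\end{enumerate}
\end{framed}

For the analysis, imagine that an estimate is drawn for every string, visited or not. Let $F(\xi)=\E[f(z)\mid\xi(z)=\xi]$. The $\xi_i$ are independent, so $F$ has an orthogonal (Efron--Stein) decomposition $F=\sum_SF_S$, with $\sum_S\E F_S^2\le1$; see~\cite[Chapter 8]{OD}. In these terms,
\begin{equation}\label{eq:ES}
Q_\sigma=-\sum_{\emptyset\ne S\subseteq B_\sigma}F_S(\xi).
\end{equation}
Extend $a_i$ to the symbol $*$ by setting $a_i=-F_{\{i\}}$. Conditioning on $z_i\notin U_i$ changes $\nu$ by at most $1/100$ in total variation, so $a_i(*)\le1/100$. Also $M(\alpha)\le\alpha^{-2}\sum_i\E F_{\{i\}}^2\le\alpha^{-2}$.

\begin{claim}\label{clm:find}
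For $\alpha\in\{1/2,1/32\}$, $\Descend(\alpha)$ reports a violation with probability $\Omega(M(\alpha))$.
\end{claim}
\begin{proof}
Call $i$ \emph{heavy} if $\xi_i\in U_i$ and $a_i(\xi_i)\ge\alpha$. Condition on a value $\xi_i=b$ that makes $i$ heavy, and on the label of $i$. Let $\sigma$ be the prefix of this label of length $\ell$. Every other coordinate lies in $B_\sigma$ independently with probability $2^{-\ell}$. Decomposing $F$ as a function of the other coordinates, as in \eqref{eq:ES}, gives $\E(Q_\sigma-a_i(b))^2\le2^{-\ell}$. So $Q_\sigma\ge3\alpha/4$ except with probability $16\alpha^{-2}2^{-\ell}$.

The probability that some prefix of length at least $20$ does not pass, or that another coordinate has the same label as $i$, is thus at most
\[
\sum_{\ell\ge20}\big(16\alpha^{-2}2^{-\ell}+4^{-\ell}\big)+d\,2^{-\Lambda}\le\tfrac12.
\]
Otherwise Step 3 examines $i$. There $\Pr[f(z)=1,f(z')=0]\ge a_i(b)\ge\alpha$, and $z\prec z'$ unless $z_i\in U_i$. A violation is therefore reported with probability at least $\alpha-1/100\ge\alpha/2$.

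Let $Y$ count the heavy coordinates, and let $Y'\le Y$ count those at which a violation is reported. We have shown that $\E Y'\ge\alpha M(\alpha)/4$. Since $Y$ is a sum of independent indicators with mean $M(\alpha)$, we have $\E Y^2\le M(\alpha)(1+\alpha^{-2})$. The claim follows from $\Pr[Y'>0]\ge(\E Y')^2/\E Y^2$.
\end{proof}

\begin{claim}\label{clm:cost}
In expectation, $\Descend(1/32)$ makes $O(\Lambda^2)$ queries, and $\Descend(1/2)$ makes $O(1+\Lambda^2M(1/32))$ queries.
\end{claim}
\begin{proof}
Fix $\sigma$ of length $\ell$ and put $\rho=2^{-\ell}$. If $\sigma$ passes, then either its estimate failed or $Q_\sigma\ge\alpha/4$. By \eqref{eq:ES}, $\E Q_\sigma^2\le\rho$, so $\sigma$ passes with probability $O(\rho)$. Thus $O(1)$ strings of each length pass in expectation, which proves the first bound.

Now let $\alpha=1/2$. Write $Q_\sigma=\sum_iX_i+Q'$, where $X_i=\one[i\in B_\sigma]\,a_i(\xi_i)$ and $Q'$ collects the terms of \eqref{eq:ES} with $|S|\ge2$. The $X_i$ are independent with mean zero, $\sum_i\E X_i^2\le\rho$, and $\E Q'^2\le\rho^2$. If $Q_\sigma\ge1/8$, then one of three events occurs.
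\begin{itemize}
\item $Q'\ge1/16$. This has probability at most $256\rho^2$.
\item Some $X_i$ exceeds $1/32$. Since $a_i(*)<1/32$, this has probability at most $\rho M(1/32)$.
\item $\sum_i\min(X_i,1/32)\ge1/16$. This has probability $O(\rho^2)$.
\end{itemize}
The last estimate is Bennett's inequality~\cite[Theorem 2.9]{BLM}. Independent variables that are at most $b$, with non-positive means and second moments summing to at most $\rho$, have sum at least $a$ with probability at most $(e\rho/(ab))^{a/b}$. Here $a/b=2$.

The expected number of passing strings of length $\ell$ is therefore $O(2^{-\ell})+M(1/32)$. Each causes $O(\ell)$ further queries. Summing over $\ell\le\Lambda$ proves the second bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:search}]
Run $\Descend(1/2)$. In addition, with probability $\Lambda^{-2}$, run $\Descend(1/32)$. By Claim~\ref{clm:find}, $s=\Omega(M(1/2))$ and $s=\Omega(\Lambda^{-2}M(1/32))$. By Claim~\ref{clm:cost}, the expected number of queries is $O(1+\Lambda^2M(1/32))=O(1+\Lambda^4s)$.
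\end{proof}

\subsection{From stable violations to heavy moves}

We now define $\Probe(x,t)$. It first queries $f(x)$. We describe the case $f(x)=1$. If $f(x)=0$, replace $f$ by $1-f$ and reverse the order in every coordinate. This preserves the violating pairs, and the cells remain nested intervals, which is all that we use about them here.

Let $J$ be the largest integer with $e^{-tJ}\ge1-2\eta$. Let $\nu=P_t(x)$, and let $U_i$ consist of the values above the depth-$J$ cell of $x_i$. Then $\nu_i(U_i)\le\Pr[G<J]\le2\eta=1/100$. The probe runs the procedure of Lemma~\ref{lem:search}. Part (a) of Lemma~\ref{lem:probe} is immediate. For part (b), it suffices to prove
\begin{equation}\label{eq:M}
M(1/2)\ge\frac t{16}\sum_{e\in\mathcal E}\frac1{|e|}.
\end{equation}

Let $e=(x,y)\in\mathcal E$ have direction $i$. Its \emph{depth} is the largest $j$ such that $x_i$ and $y_i$ share a cell of depth $j$. The distributions $P_t(x)$ and $P_t(y)$ can be coupled to agree whenever $G\le j$ in coordinate $i$. Since both endpoints are stable,
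\begin{equation}\label{eq:depth}
1-2\eta\le P_tf(x)-P_tf(y)\le e^{-t(j+1)}.
\end{equation}
In particular, $j+1\le J$.

Fix a direction $i$ and a depth $j$ that occur together in $\mathcal E$, and let $\mathcal E_{i,j}$ be the corresponding set of violations. Let $C$ be the depth-$j$ cell of $x_i$. Let $W$ be the part of $C$ above the depth-$(j+1)$ cell of $x_i$. Then $W\subseteq U_i$, the set $W$ is a union of depth-$(j+1)$ cells, and $y_i\in W$ for every $(x,y)\in\mathcal E_{i,j}$. Put
\[
g(b)=\E_{z\sim\nu}[f(z)\mid z_i=b],\qquad W'=\{b\in W:g(b)\le1/4\}.
\]
Every $b\in W'$ satisfies $a_i(b)\ge1-\eta-1/4\ge1/2$.

Let $S$ be the transition matrix of the noise in coordinate $i$, conditioned on $G\ge j+1$. It is doubly stochastic and never leaves $W$. For $(x,y)\in\mathcal E_{i,j}$, stability of $y$ and \eqref{eq:depth} give $(Sg)(y_i)\le\eta/(1-2\eta)\le1/8$. By Markov's inequality, row $y_i$ of $S$ puts mass at least $1/2$ on $W'$. The columns of $S$ sum to $1$, so $|W'|\ge|\mathcal E_{i,j}|/2$.

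By \eqref{eq:depth} again, $\Pr[G=j]=e^{-t(j+1)}(e^t-1)\ge t/2$. Since the violations are well placed, $|C|\le4|e|$ for each $e\in\mathcal E_{i,j}$. Hence
\[
\nu_i(W')\ge\Pr[G=j]\,\frac{|W'|}{|C|}\ge\frac t4\cdot\frac{|\mathcal E_{i,j}|}{|C|}\ge\frac t{16}\sum_{e\in\mathcal E_{i,j}}\frac1{|e|}.
\]
For fixed $i$, the sets $W$ of different depths are disjoint. Summing over $i$ and $j$ proves \eqref{eq:M}, and with it Lemma~\ref{lem:probe}. \qed

\section{One Trial: Proof of Lemma~\ref{lem:trial}}\label{sec:trial}

A \emph{path} is a sequence $\omega=(Z_0,\dots,Z_K,X)$ of points. A \emph{random path} has $Z_0$ uniform, $Z_{k+1}\sim P_{(t_k-t_{k+1})/2}(Z_k)$, and $X\sim P_{t_K/2}(Z_K)$. Thus $X\sim P_{t_k/2}(Z_k)$ given $Z_0,\dots,Z_k$. A \emph{$k$-sibling} of $\omega$ is obtained by keeping $Z_0,\dots,Z_k$ and redrawing the rest. Write $f(\omega)=f(X)$, and put
\[
m_k(\omega):=P_{t_k/2}f(Z_k),\qquad q_k(\omega):=|f(\omega)-m_k(\omega)|.
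\]
Then $q_k(\omega)$ is the probability that a $k$-sibling of $\omega$ has a different value of $f$. Since the noise is symmetric, a random path satisfies
\begin{equation}\label{eq:q}
\E[q_k(\omega)\mid X]=p_{t_k}(X).
\end{equation}

The procedure $\Trial$ draws a random path $\omega$ and calls $\Explore(\omega,0)$. Every call uses fresh randomness.

\begin{framed}
\noindent$\Explore(\omega,k)$, where $\omega$ ends at $X$:
\begin{enumerate}[noitemsep]
\item If $k=0$, run $\Probe(X,t_0)$. If $k\ge1$, do the following with probability $2^{-k}$: draw $y\sim P_{t_{k-1}}(X)$, and if $f(y)\ne f(X)$, run $\Probe(X,t_k)$ independently $4^k$ times.
\item If $k<K$, do the following twice: draw a $k$-sibling $\omega'$ of $\omega$, and if $f(\omega')\ne f(\omega)$, call both $\Explore(\omega,k+1)$ and $\Explore(\omega',k+1)$.
\end{enumerate}
\end{framed}

Recursing on both members of a disagreeing pair gives an exact formula for the paths that reach each level.

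\begin{claim}\label{clm:intensity}
Start $\Explore(\omega,j)$ from a random path, possibly conditioned on $Z_0,\dots,Z_{j-1}$. For $j<k\le K$ and every function $\phi$ on paths, the expected sum of $\phi$ over the calls at level $k$ is $2^{k-j+1}\,\E[q_{k-1}\phi]$. The last expectation is under the law of the starting path.
\end{claim}
\begin{proof}
Let $\rho_k(\omega)$ be the expected number of calls $\Explore(\omega,k)$, divided by the probability of $\omega$ under the starting law. Then $\rho_j=1$. For $k\ge j$, a path with this law and its $k$-sibling $\omega'$ are exchangeable. Hence
\[
\rho_{k+1}(\omega)=2\,\E_{\omega'}\Big[\one[f(\omega')\ne f(\omega)]\,\big(\rho_k(\omega)+\rho_k(\omega')\big)\Big].
\]
This gives $\rho_{j+1}=4q_j$. Suppose $\rho_k=2^{k-j+1}q_{k-1}$. Two $k$-siblings share $m_{k-1}$, so if their values differ then $q_{k-1}(\omega)+q_{k-1}(\omega')=1$. Therefore $\rho_{k+1}=2^{k-j+2}q_k$.
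\end{proof}

\subsection{The cost of a trial}

\begin{claim}\label{clm:spectral}
We have $\E p_{t_k}\le4^{-k}\Gamma$ for $0\le k\le K$, and $\sum_{k=0}^K4^k\,\E p_{t_k}^2\le3\Gamma$.
\end{claim}
\begin{proof}
Since $f$ is Boolean, $\E p_t=2\langle f,(I-P_t)f\rangle$ and $\E p_t^2=\|(I-P_t)f\|_2^2$. Expand $f$ in an orthonormal eigenbasis of $L$. For each eigenvalue $\lambda\ge0$, the ratio $(1-e^{-t\lambda})/t$ is non-increasing in $t$. So $\E p_{t_k}\le(t_k/\tau)\,\E p_\tau=4^{-k}\Gamma$. Summing geometric series, we also have
\[
\sum_{k=0}^K\frac{(1-e^{-t_k\lambda})^2}{t_k}\le\sum_{k=0}^K\min\Big(t_k\lambda^2,\frac1{t_k}\Big)\le\frac83\min\Big(\lambda,\frac1\tau\Big)\le\frac{16}3\cdot\frac{1-e^{-\tau\lambda}}\tau.
\]
Thus $\sum_k\E p_{t_k}^2/t_k\le3\,\E p_\tau/\tau$. Divide by $\sqrt d$.
\end{proof}

By Claim~\ref{clm:intensity} and \eqref{eq:q}, the expected number of calls at level $k\ge1$ is $2^{k+1}\E p_{t_{k-1}}\le8\cdot2^{-k}\Gamma$. Each call makes $O(1)$ queries outside its probes and recursive calls. The expected number of probes is
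\[
1+\sum_{k=1}^K2^{k+1}\cdot2^{-k}\cdot4^k\,\E\big[q_{k-1}(\omega)\,p_{t_{k-1}}(X)\big]=1+2\sum_{k=1}^K4^k\,\E p_{t_{k-1}}^2\le1+24\Gamma.
\]
This proves part (a).

\subsection{The success probability of a trial}

Let $V$ be the set of points that are not $\tau$-stable, so that $\mu(V)\le\E p_\tau/\eta$. Consider a well-placed axis violation $e$ that avoids $V$. Its \emph{level} is the least $k\le K$ such that both endpoints are $t_k$-stable. If $k\ge1$, assign $e$ to an endpoint that is not $t_{k-1}$-stable. If $k=0$, assign it to either endpoint.

Let $w_k(x)$ be $1/\sqrt d$ times the total weight of the violations of level $k$ assigned to $x$. By Lemma~\ref{lem:weights}, $\sum_kw_k(x)\le1$ for every $x$, and
\begin{equation}\label{eq:mass}
\E_x\sum_kw_k(x)\ge\frac1{\sqrt d}\Big(n^{-d}\sum_{e\text{ well placed}}w(e)-\sqrt d\,\mu(V)\Big).
\end{equation}
It suffices to show that the trial succeeds with probability at least a constant times the left side.

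By Lemma~\ref{lem:probe}(b), $\Probe(x,t_k)$ succeeds with probability at least $c\,4^{-k}w_k(x)$. So $4^k$ such probes succeed with probability $\Omega(w_k(x))$. If $k\ge1$ and $w_k(x)>0$, then $p_{t_{k-1}}(x)>\eta$. Hence, for an absolute constant $\gamma>0$, Step 1 of $\Explore(\omega,k)$ succeeds with probability at least $\gamma2^{-k}w_k(X)$. Define
\[
r_0(\omega):=w_0(X),\qquad r_k(\omega):=w_k(X)\,\one[q_{k-1}(\omega)\ge\eta/2]\quad(k\ge1).
\]
For the analysis, toss an extra coin when Step 1 succeeds to decide whether the call \emph{scores}. Choose its bias so that $\Explore(\omega,k)$ scores with probability exactly $\gamma2^{-k}r_k(\omega)$. Let $Y$ be the number of calls that score.

If $k\ge1$ and $w_k(X)>0$, then \eqref{eq:q} gives $\E\big[q_{k-1}\one[q_{k-1}\ge\eta/2]\mid X\big]\ge\eta/2$. By Claim~\ref{clm:intensity},
\begin{equation}\label{eq:first}
\E Y=\gamma\Big(\E r_0+2\sum_{k\ge1}\E[q_{k-1}r_k]\Big)\ge\gamma\eta\;\E_x\sum_kw_k(x).
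\end{equation}

We must still rule out that the scores are concentrated in rare trials. Let $\gamma2^{-k}\Phi_k(\omega)$ be the expected number of scores in $\Explore(\omega,k)$, including those of its recursive calls.

\begin{claim}\label{clm:value}
For every $k$ and $\omega$, we have $\Phi_k(\omega)\le\Phi:=1+4/\eta$.
\end{claim}
\begin{proof}
We have $\Phi_K=r_K$. For $k<K$, with $\omega'$ a $k$-sibling of $\omega$,
\begin{equation}\label{eq:rec}
\Phi_k(\omega)\le r_k(\omega)+q_k(\omega)\,\Phi_{k+1}(\omega)+\E_{\omega'}\Phi_{k+1}(\omega').
\end{equation}
Apply Claim~\ref{clm:intensity} with $j=k+1$, and use $q_\ell\le1$ and $\sum_\ell w_\ell\le1$. This gives
\[
\E_{\omega'}\Phi_{k+1}(\omega')\le2\,\E_{\omega'}\sum_{\ell>k}r_\ell(\omega')\le2\,\Pr_{\omega'}\big[q_\ell(\omega')\ge\eta/2\text{ for some }\ell\ge k\big].
\]
The sequence $m_k(\omega'),\dots,m_K(\omega'),f(\omega')$ is a martingale in $[0,1]$ that starts at $m_k(\omega)$. On the event above, some term is at least $\eta/2$ and some term is at most $1-\eta/2$. By Doob's maximal inequality, the event has probability at most
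\[
\frac2\eta\min\big(m_k(\omega),1-m_k(\omega)\big)\le\frac2\eta\big(1-q_k(\omega)\big).
\]
The last term of \eqref{eq:rec} is therefore at most $(4/\eta)(1-q_k(\omega))$. Downward induction on $k$ now gives $\Phi_k(\omega)\le\sum_{\ell\ge k}r_\ell(\omega)+4/\eta\le\Phi$.
\end{proof}

Charge each ordered pair of distinct scores to the deepest call that contains both. Given its path and the siblings that it draws, a call at level $k$ consists of at most five independent parts: Step 1 and up to four recursive calls. By Claim~\ref{clm:value}, each part has at most $\gamma2^{-k}\Phi$ expected scores. So the expected charge to the call is at most $4\gamma2^{-k}\Phi$ times the expected number of scores within it.

Each score lies within at most one call of each level. Summing over calls and levels gives $\E[Y(Y-1)]\le8\gamma\Phi\,\E Y$. Consequently
\[
\Pr[Y>0]\ge\frac{(\E Y)^2}{\E Y^2}\ge\frac{\E Y}{1+8\gamma\Phi}.
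\]
Together with \eqref{eq:mass} and \eqref{eq:first}, this proves part (b). \qed

\section{The Monotonicity Tester}\label{sec:tester}

Our estimates can be averaged over the choice of $f$. We therefore state the result for a random function, which gives all our upper bounds at once.

\begin{theorem}\label{thm:random}
Let $\cF$ be a distribution on Boolean functions over $[n]^d$ with $\E_{f\sim\cF}[\eps_f]\ge\eps$. The algorithm below draws independent functions from $\cF$, makes $O(\sqrt d/\eps)$ queries in total, and finds a violation of one of them with probability at least $4/5$.
\end{theorem}

\begin{framed}
\noindent\textbf{The tester.} Here $C_1$ and $C_2$ are sufficiently large absolute constants.
\begin{enumerate}[noitemsep]
\item Let $K$ be least with $t_K\le10^{-6}\eps/d$. Put $\tau=t_K$ and $T=\lceil C_1\sqrt d/\eps\rceil$.
\item Repeat $T$ times: draw $f\sim\cF$, shifts, a uniform $x$, and $y\sim P_\tau(x)$. Reject if $(x\wedge y,x)$ is a violation.
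\item Repeat $T$ times: draw $f\sim\cF$ and shifts, and run $\Trial$. Reject as soon as a probe ends having reported a violation. Abandon this step once it has made $C_2T$ queries.
\item Accept.
\end{enumerate}
\end{framed}

\begin{proof}
The query bound is built into the algorithm. Let $v=\E_f[\viol_\tau]$. By the choice of $K$, we have $\tau>10^{-6}\eps/(4d)$. If $v\ge\tau\sqrt d$, then $v=\Omega(\eps/\sqrt d)$, and Step 2 finds a violation with probability at least $9/10$.

Suppose that $v<\tau\sqrt d$. By Lemma~\ref{lem:noise}, $\E_{f,\theta,x}\,p_\tau(x)\le24\tau\sqrt d$, and so $\E_{f,\theta}\Gamma\le24$. Choose the weights of Lemma~\ref{lem:weights} for each $f$ before the shifts are drawn. Each axis violation is well placed with probability at least $1/2$. By Lemma~\ref{lem:trial}(b), one iteration of Step 3 succeeds with probability at least
\[
\frac c{\sqrt d}\Big(\frac\eps{22}-\frac{24\,\tau d}\eta\Big)\ge\frac{c\,\eps}{44\sqrt d}.
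\]
Without its query limit, Step 3 would therefore find a violation with probability at least $9/10$.

We bound the expected cost of Step 3 without the limit. By Lemma~\ref{lem:trial}(a), it starts $O(T)$ probes and makes $O(T)$ other queries in expectation. Given the past, a probe with success probability $s$ costs $O(1+s\log^4(2d))$ in expectation. The expected sum of $s$ over the probes that are started equals the expected number of successful probes. This is at most $1$, because we stop at the first success. The expected cost is thus $O(T+\log^4(2d))=O(T)$. By Markov's inequality, the limit is reached with probability at most $1/10$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:main}:} Let $\cF$ be concentrated on $f$. The tester rejects only after seeing a violation, so it is one-sided. \qed

\paragraph{Proof of Theorem~\ref{thm:cont}:} We use the domain reduction theorem of~\cite[Theorem 1.4]{BCS20}. Let $\mathbf T=T_1\times\dots\times T_d$, where $T_i$ consists of $k$ independent samples from $\mu_i$, and view the restriction $f_{\mathbf T}$ as a function on $[k]^d$. The theorem states that $\E[\eps_{f_{\mathbf T}}]\ge\eps_f-Cd/k^{1/7}$ for an absolute constant $C$. Take $k=\lceil(2Cd/\eps)^7\rceil$, and apply Theorem~\ref{thm:random} to the distribution of $f_{\mathbf T}$ with parameter $\eps/2$. If $f$ is monotone, so is every $f_{\mathbf T}$. \qed

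\paragraph{$L_p$-testing:} We use the thresholding idea of~\cite{BRY}. For $f\colon[n]^d\to[0,1]$, let $\cF$ be the distribution of $f_\lambda=\one[f>\lambda]$ for uniform $\lambda\in[0,1]$. If $f$ is monotone, so is every $f_\lambda$. Let $g_\lambda$ be a monotone Boolean function nearest to $f_\lambda$. Then $g=\E_\lambda g_\lambda$ is monotone, and $\|f-g\|_p^p\le\|f-g\|_1\le\E_\lambda[\eps_{f_\lambda}]$. So if $f$ is $\eps$-far from monotone in $L_p$, Theorem~\ref{thm:random} applies with parameter $\eps^p$.

\section{Lower Bounds: Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

It is enough to treat $n=2$. Given $g$ on $\{0,1\}^d$, define $f(x)=g(\one[x_1>n/2],\dots,\one[x_d>n/2])$. If $g$ is monotone, so is $f$. Also $\eps_f\ge\eps_g$, because the sets $\prod_i\{a_i,a_i+n/2\}$ with $a\in[n/2]^d$ partition $[n]^d$ into copies of $g$.

\subsection{Adaptive testers}

By~\cite[Theorem 1]{CCCPS}, for each $c>0$ there is $\eps_0>0$ such that every adaptive, two-sided $\eps_0$-tester on $\{0,1\}^{d'}$ makes $\Omega((d')^{1/2-c})$ queries. We hide one such instance among $\Omega(1/\eps)$ others, using Talagrand's random DNF~\cite{Tal} as an address.

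Put $d'=\lfloor d/2\rfloor$, $m=d-d'$ and $\eps_c=2^{-9}\eps_0$. Let $k$ be the largest integer with $2^{-k-1}\eps_0\ge\eps$. Then $k\ge8$ and $k^2\le d\le2m$. Choose $2^{k-7}$ terms on $\{0,1\}^m$, each a conjunction of $k$ independent uniformly chosen variables. Fix one term and let $a$ be a uniform point that satisfies it. Any given other term is satisfied with probability
\[
\E(|a|/m)^k\le2^{-k}\,\E\, e^{k(2|a|/m-1)}\le2^{-k}e^{k^2/m+k^2/(2m)}\le21\cdot2^{-k}.
\]
So $a$ satisfies some other term with probability less than $1/4$. By averaging, we can fix the terms so that $M=2^{k-8}=\Omega(\eps_0/\eps)$ of them are \emph{good}. This means that the term is the only one satisfied on at least a $2^{-k-1}$ fraction of $\{0,1\}^m$.

Given functions $g_r$ on $\{0,1\}^{d'}$, one for each term, define
\[
F(a,y)=\begin{cases}0&\text{if $a$ satisfies no term,}\\ g_r(y)&\text{if $a$ satisfies only term $r$,}\\ 1&\text{if $a$ satisfies at least two terms.}\end{cases}
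\]
If every $g_r$ is monotone, so is $F$. If $\eps_{g_r}\ge\eps_0$ for some good $r$, then $\eps_F\ge\eps$.

Suppose an $\eps$-tester makes $q$ queries. Let $\mathcal Y$ be any distribution on monotone functions of $d'$ variables. When all the $g_r$ are drawn independently from $\mathcal Y$, some good $g_r$ receives at most $q/M$ queries in expectation. Put an unknown function $g$ in that position, and draw the others from $\mathcal Y$. Reject if the tester rejects or attempts more than $10q/M$ queries to $g$. This algorithm rejects $g\sim\mathcal Y$ with probability at most $1/3+1/10$. It rejects every $g$ with $\eps_g\ge\eps_0$ with probability at least $2/3$.

Since $\mathcal Y$ was arbitrary, the minimax theorem gives a single randomized algorithm with at most $10q/M$ queries and the following property. Its rejection probability on any $\eps_0$-far function exceeds that on any monotone function by at least $1/5$. A constant number of repetitions makes it an $\eps_0$-tester. Hence $q/M=\Omega(d^{1/2-c})$, which proves (a).

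\subsection{Non-adaptive one-sided testers}

KMS prove a bound of this form for pair testers. We combine a banded anti-dictator with the counting argument of Fischer et al.~\cite{FLNRRS}.

Let $k=\lceil C\eps\sqrt d\rceil+1=O(\eps\sqrt d)$ for a large constant $C$. If $\eps_1$ is small enough, there are $\Omega(\sqrt d/k)$ disjoint bands of $k$ consecutive Hamming weights, all within $\sqrt d$ of $d/2$. Choose one of these bands and a coordinate $i$ uniformly at random. Let $f$ be $0$ below the band, $1$ above it, and $1-x_i$ inside it. The edges in direction $i$ inside the band form a matching of $\Omega((k-1)2^d/\sqrt d)$ violations. So $\eps_f\ge\eps$ when $C$ is large.

A one-sided tester can reject only if it has queried a violation. Such a pair is comparable, lies in the band, and differs in coordinate $i$. Fix a set of $q$ queries, and let $q_B$ of them lie in band $B$. A spanning forest of their comparability graph has at most $q_B$ edges, each of Hamming length less than $k$. Any coordinate on which a comparable pair differs must differ along some edge of this forest. There are thus at most $kq_B$ such coordinates. Averaging over the band and over $i$, the queries contain a violation with probability
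\[
O\Big(\frac k{\sqrt d}\sum_B\frac{kq_B}d\Big)=O\Big(\frac{q\,\eps^2}{\sqrt d}\Big).
\]
This proves (b). \qed

\end{document}
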